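\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\numberwithin{equation}{section}

\def\bbR{{\mathbb R}}
\def\bbZ{{\mathbb Z}}
\def\bbE{{\bf E}}
\def\bbP{{\bf P}}
\def\Pw{{\mathsf P}}
\def\Fol{\mathrm{Fol}}
\def\eps{\varepsilon}
\let\phi=\varphi
\def\qed{\hfill $\square$}

\begin{document}

\title{Linear growth and limit shapes for the frog model on amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the frog model, in which random walkers wake the sleeping
particles they meet, on the Cayley graph of an infinite finitely
generated group. We prove that on every amenable group, and at every
positive density of particles, the time needed to reach a vertex is at
most linear in its distance from the origin, with a superpolynomial tail.
Hence time constants exist. Linear growth at all densities characterizes
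amenability. We also prove the shape theorem on all groups of polynomial
growth, where it was known only under commutativity assumptions. The
limit is a Carnot--Carath\'eodory ball.
\\[.3cm] {\bf Keywords:} frog model, amenable group, shape theorem,
subadditive ergodic theorem
\end{abstract}

\section{Introduction and results}
\label{intro}

The subject of this paper is the frog model on a Cayley graph. Each vertex
carries a random number of sleeping particles, called frogs. Those at the
origin are woken at time zero. An awake frog performs a simple random walk
and wakes all the frogs at the vertices it visits. We ask on which groups
the visited set spreads at linear speed, and whether it has a limit shape.

On $\bbZ^d$ both questions were answered by Alves, Machado and
Popov~\cite{AMP}; see also \cite{AMPR,RS}. Their proof rests on two ideas.
If each frog is given its trajectory in advance, the passage times are
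subadditive. These times are also integrable, because one frog starts a
cascade which, stage after stage, produces enough independent walkers to
hit any given target.

Coletti and de Lima~\cite{CL1} proved linear growth, with one frog per
vertex, on groups of polynomial growth of degree at least three, and
obtained a limit shape in the abelian case. Their later general
criterion~\cite{CL2} gives a shape for the frog model only under a
commutativity hypothesis \cite[Example~3.5]{L}. On regular trees the
growth is linear at high density~\cite{HJJ}. For general amenable graphs,
Angel, de la Riva, Hermon and Shi~\cite{ARHS} ask whether the passage times
are even finite. The subadditive method needs more than that, namely
integrability.

Here are the formal definitions. Let $\Gamma$ be an infinite group with
identity $o$ and a symmetric generating set of $\Delta<\infty$ elements.
Write $d$ for the left-invariant word metric, $\|x\|=d(o,x)$, and $B(x,r)$
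for the balls. Let $(\eta(x))_{x\in\Gamma}$ be i.i.d.\ nonnegative integers
with $\bbP[\eta\ge1]>0$. A vertex $x$ is {\it occupied\/} if $\eta(x)\ge1$.
Let $S^{x,k}$, $k\ge1$, be independent simple random walks from~$x$. Put
\[
t(x,z)=\min\{n: S^{x,k}_n=z\mbox{ for some }k\le\eta(x)\},
\]
with $\min\emptyset=\infty$, and
\[
T(x,z)=\inf\Big\{\sum_{i=1}^k t(x_{i-1},x_i):\ k\ge0,\ x_0=x,\ x_k=z\Big\}.
\]
Let $\bbP^o=\bbP[\,\cdot\mid\eta(o)\ge1]$. Under $\bbP^o$, the set visited
by time $n$ is $\xi_n=\{x:T(o,x)\le n\}$. Clearly $T(o,x)\ge\|x\|$. Our
main result is a bound in the other direction.

\begin{thm}
\label{linear}
If $\Gamma$ is amenable, there is $C<\infty$ such that
\[
\bbP^o[T(o,x)>n]\le C\exp\{-\log^2n\}
\qquad\mbox{for all }x\ne o\mbox{ and }n\ge C\|x\|.
\]
If $\Gamma$ is not amenable and $\bbE\eta$ is small enough, then
$\bbP^o[T(o,x)<\infty]\to0$ as $\|x\|\to\infty$.
\end{thm}

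No assumption is made on the volume growth, on the F\o lner function or on
the presentation of $\Gamma$. The subadditive ergodic theorem then gives
the following.

\begin{thm}
\label{constant}
Let $\Gamma$ be amenable and let $g\in\Gamma$ have infinite order. There is
a constant $\mu(g)$ such that, $\bbP^o$-a.s., $T(o,g^n)/n\to\mu(g)$ as
$n\to\infty$ along those $n$ for which $g^n$ is occupied. Moreover,
\[
\lim_n \|g^n\|/n\ \le\ \mu(g)\ \le\ C\lim_n \|g^n\|/n,
\]
where $C$ does not depend on $g$.
\end{thm}

The shape theorem requires a way of rescaling the group. If $\Gamma$ has
polynomial growth, it contains a torsion-free nilpotent subgroup $\Gamma_0$
of finite index~\cite{G}. Let $G_\infty$ be the graded Lie group associated
with the Mal'cev completion of $\Gamma_0$, and let $(\delta_t)_{t>0}$ be
its dilations. As usual, exponential coordinates identify $\Gamma_0$ with
a subset of $G_\infty$, and the sets $\delta_{1/n}(\Gamma_0\cap B(o,n))$
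stay in a fixed compact set~\cite{Pa}. For $\Gamma_0=\bbZ^d$ this is the
ordinary rescaling in $\bbR^d$.

\begin{thm}
\label{shape}
Let $\Gamma$ have polynomial growth and let $\bbE\eta<\infty$. There are a
deterministic subadditive function $\bar\mu$ on $\Gamma$, comparable to the
word length, and a Carnot--Carath\'eodory ball ${\sf A}\subset G_\infty$
with the following property. For every $0<\eps<1$, $\bbP^o$-a.s.\ for all
large $n$,
\begin{gather}
\{\bar\mu\le n-Cn^{2/3}\}\subset\xi_n\subset\{\bar\mu\le n+Cn^{2/3}\},
\label{sh1}\\
\Gamma_0\cap\delta_{(1-\eps)n}{\sf A}\ \subset\ \Gamma_0\cap\xi_n\
\subset\ \delta_{(1+\eps)n}{\sf A}.\label{sh2}
\end{gather}
\end{thm}

The norm that defines ${\sf A}$ is allowed to be asymmetric.

We keep the plan of~\cite{AMP}, but the cascade has to be rebuilt. On
$\bbZ^d$, polynomially many frogs suffice to hit a target at a given
distance. On a general group one may need exponentially many, and the
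F\o lner sets may be arbitrarily large. We use a F\o lner set only once, to
connect most vertices to their neighbors. The remaining holes are repaired
in stages by frogs returning from the connected part. Returning frogs were
used in a similar way on trees in \cite{HJJ,MR}. To show that the holes are
thin enough to be repaired, we use the {\it absence\/} of much better
F\o lner sets at the scale under consideration.

Section~\ref{basics} collects facts on random walks and product measures,
and compares the frog model with an undirected model. In
Section~\ref{subadd} we prove the tail estimate needed for the subadditive
ergodic theorem. The three theorems are proved in Section~\ref{AS}.

\section{Basic facts}
\label{basics}

Constants $c,C,C_1,\ldots$ and the meaning of ``large'' may depend on the
Cayley graph and on the law of~$\eta$. We set
$p=\min\{1/2,\bbP[\eta\ge1]\}$.

\subsection{On simple random walks}

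Let $P$ be the transition operator, which is symmetric. Let $\Pw_x$ be the
law of the walk $X$ from $x$, and $\tau_W$ the hitting time of $W$. Put
$G_s=\sum_{0\le i<s}P^i$ and $Q_s=G_s/s$.

\begin{lem}
\label{green}
We have $G_s(x,y)\le\Pw_x[\tau_y<s]\,G_s(o,o)$ and
$G_s(o,o)\le2\sqrt{\Delta s}$.
\end{lem}

\noindent{\it Proof.} The first bound is the Markov property at $\tau_y$.
For the second, let $f=G_s(\cdot,o)$, so that $(I-P)f\le{\bf 1}_o$ and
$\sum f=s$. If $x,x'$ are adjacent and $f(x)>f(x')$, summing $(I-P)f$ over
the finite set $\{f\ge f(x)\}$ gives $f(x)-f(x')\le\Delta$. Hence
$f\ge f(o)/2$ on at least $f(o)/(2\Delta)$ vertices, and
$s\ge f(o)^2/(4\Delta)$. \qed

\medskip
For finite $F$, let $\partial F$ be the set of edges leaving $F$. For
amenable $\Gamma$ and real $k\ge1$ define
\[
\Fol(k)=\min\{|F|:F\neq\emptyset,\ |\partial F|\le|F|/k\},\qquad
\ell(k)=\log\Fol(k).
\]
Note that $\Fol(k)\ge k$. By symmetry of $P$, a set $F$ as in this
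definition satisfies
\begin{equation}
\label{exit}
\sum_{z\in F}\Pw_z[\tau_{\Gamma\setminus F}\le n]\le n|F|/k .
\end{equation}
If $\Gamma$ has polynomial growth, then for large $k$ one of the balls of
radius at most $k^2$ is such a set, so $\ell(k)=O(\log k)$. Otherwise
$|B(o,r)|/r^A\to\infty$ for every $A$ \cite{G,DW}. Since
$\Fol(k)\ge c|B(o,ck)|$ by~\cite{CS}, in that case
\begin{equation}
\label{super}
\Fol(k)/k^A\to\infty\qquad\mbox{for every }A .
\end{equation}

The next lemma is a form of the standard passage from isoperimetry to heat
kernel decay.

\begin{lem}
\label{decay}
Let $J$ be a large integer and suppose that $\Fol(J^{1/3})>16vJ^{600}$. If
$\phi\ge0$ is supported on at most $v$ vertices, then
$\|P^i\phi\|_2\le J^{-300}\|\phi\|_2$ for all $i\ge J$. In particular
$P^i(x,y)\le J^{-300}$ for $i\ge J$.
\end{lem}

\noindent{\it Proof.} Suppose that $\|\phi\|_2=1$ and
$\|P^J\phi\|_2>\eps:=J^{-300}$. For some $i<J$ the function $u=P^i\phi$
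satisfies $\|Pu\|_2\ge\eps^{1/J}\|u\|_2$. Put $f=u+Pu$. Then
$\|f\|_2\ge\|u\|_2\ge\eps$, $\|f\|_1\le2\sqrt v$, and
\[
\langle f,(I-P)f\rangle\le2\langle u,(I-P^2)u\rangle
\le CJ^{-1}(\log J)\|f\|_2^2 .
\]
Let $h=(f-a)_+$ with $a=\|f\|_2^2/(4\|f\|_1)$. Then
$\|h\|_2^2\ge\|f\|_2^2/2$, the Dirichlet form of $h$ is at most that of
$f$, and the support of $h$ has at most $\|f\|_1/a\le16v/\eps^2$ points. By
Cheeger's inequality \cite[Chapter~6]{LP}, some level set $F$ of $h$ has
$|\partial F|/|F|\le C(J^{-1}\log J)^{1/2}\le J^{-1/3}$. This contradicts
the hypothesis. \qed

\subsection{On product measures}

Let $\omega=(\omega_x)_{x\in\Gamma}$ be an i.i.d.\ field. A {\it local set
of size at most $v$} is a random set of the form
$H=\{x:(\omega_{xa})_{a\in S}\in E\}$, where $S$ and $E$ are deterministic
and $|S|\le v$. Its {\it density\/} is $\bbP[o\in H]$. The following is a
finite-scale version of the spectral bound of Lyons and Nazarov~\cite{LN}.

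\begin{lem}
\label{cov}
Let $J,v$ be as in Lemma~\ref{decay}. Let $H$ be a local set of size at
most $v$ and density $g$, and let $X$ be an independent walk from $o$. Then
$\bbP[X_i\in H,\,X_j\in H]\le g^2+J^{-300}$ whenever $j-i\ge J$.
\end{lem}

\noindent{\it Proof.} By invariance we may take $i=0$. Let
${\bf 1}\{o\in H\}-g=\sum_{\emptyset\ne U\subset S}f_U$ be the Hoeffding
decomposition, with $f_U=0$ for all other $U$. Put
$\psi(a)^2=\sum_{U\ni a}\|f_U\|_2^2/|U|$. Then $\psi$ is supported on $S$
and $\|\psi\|_2\le1$. By orthogonality and Cauchy--Schwarz, the covariance
of ${\bf 1}\{o\in H\}$ and ${\bf 1}\{z\in H\}$ is at most
\[
\sum_U\|f_U\|_2\|f_{zU}\|_2
=\sum_a\sum_{U\ni a}\frac{\|f_U\|_2\|f_{zU}\|_2}{|U|}
\le\sum_a\psi(a)\psi(za).
\]
The average of the last sum over $z=X_j$ is $\langle\phi,P^j\phi\rangle$,
where $\phi(a)=\psi(a^{-1})$. Now apply Lemma~\ref{decay}. \qed

\begin{thm}[\cite{T}, Theorem 4.1.1]
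\label{tal}
Let $E,E'$ be events in a finite product of probability spaces. Suppose
that for each $\omega\in E$ there is a nonempty set $I$ of coordinates such
that every $\omega'\in E'$ differs from $\omega$ in at least $u\sqrt{|I|}$
coordinates of $I$. Then $\bbP[E]\,\bbP[E']\le e^{-u^2/4}$.
\end{thm}

\subsection{On Poisson links}

A {\it layer\/} of {\it weight\/} $w$ and {\it cost\/} $\kappa$ is a
Poisson process of finite subsets of $\Gamma$, called {\it links}, whose
intensity $\nu$ satisfies
\begin{equation}
\label{layer}
\nu\{e: z\in e,\ e\cap W\ne\emptyset\}\le w\,\Pw_z[\tau_W\le\kappa]
\qquad\mbox{whenever }z\notin W.
\end{equation}
Different layers are always independent. Given finitely many layers, let
$\rho(x,y)$ be the least total cost of a chain of links joining $x$ to $y$.
This is a symmetric distance.

Our layers are obtained as follows. Take a random vector of times
$0=i_0\le\dots\le i_K\le\kappa$. From each vertex start a Poisson number,
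of mean $w/(2K+2)$, of independent walks, each with its own independent
copy of the vector. Each walk gives the link $\{X_{i_0},\ldots,X_{i_K}\}$.
Seen from any one of these $K+1$ points, the past and the future are two
simple random walks, so (\ref{layer}) holds. When $K=1$ we speak of a {\it
layer of pairs}.

The next lemma applies the replacement method of McDiarmid~\cite{M}; for a
related comparison of frog models see~\cite{JJ}.

\begin{lem}
\label{compare}
Fix $y\in\Gamma$ and finitely many layers of total weight at most $p$,
where (\ref{layer}) is required only for $z\ne y$. Consider the frog model
with the frogs at $o$ removed. For every finite set $R$ and every $n$,
\[
\bbP\Big[\min_{z\in R}T(z,y)>n\Big]\le2\,\bbP\Big[\min_{z\in R}\rho(z,y)>n\Big].
\]
\end{lem}

\noindent{\it Proof.} View a link as a set of arrows, one for each ordered
pair of its points, each having the cost of the layer. Let $E$ be the event
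that a directed path of cost at most $n$ leads from $R$ to $y$. Only
finitely many vertices and possible links matter. We make two kinds of
replacement, one at a time, and none decreases $\bbP[E]$.

First, take a possible link $e$ of some layer. Replace it by independent
copies, one for each $z\in e$, where the copy for $z$ supplies only the
arrows out of $z$. Condition on all other arrows. A path that uses several
arrows of $e$ can be shortened to use at most one. So if $e$ is pivotal
for $E$, the arrows out of a single $z\in e$ suffice, and these are present
with the same probability as before.

Now the families of arrows out of different vertices are independent. Fix
$z\ne y$ and condition on the arrows out of the other vertices. Either $E$
already holds, or there is a function $b$ such that $E$ holds exactly when
some arrow $z\to u$, $u\neq z$, has cost at most $b(u)$. Let the layers
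have weights $w_i$ and costs $\kappa_i$, and let
$W_i=\{u\ne z:b(u)\ge\kappa_i\}$. By (\ref{layer}), the conditional
probability of $E$ is at most
\[
\sum_iw_i\,\Pw_z[\tau_{W_i}\le\kappa_i]\le
p\,\Pw_z[\tau_u\le b(u)\mbox{ for some }u\ne z].
\]
So we may replace the arrows out of $z$ by those of a single frog, present
with probability $p$.

We have reached the frog model with Bernoulli$(p)$ frogs. Conditioning $o$
to be empty costs a factor of at most $2$, and adding frogs only decreases
$T$. \qed

\section{Subadditive ergodic theorem}
\label{subadd}

Throughout this section $\Gamma$ is amenable. We shall use the following
theorem.

\begin{thm}[Kingman~\cite{Ki}]
\label{kingman}
Let $Y(m,n)\ge0$, $0\le m<n$, satisfy $Y(0,n)\le Y(0,m)+Y(m,n)$. Suppose
that $Y(m+1,n+1)=Y(m,n)\circ\sigma$ for an ergodic measure-preserving map
$\sigma$, and that $\bbE Y(0,1)<\infty$. Then $Y(0,n)/n$ converges a.s.\ to
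$\inf_n\bbE Y(0,n)/n$.
\end{thm}

Enumerate $\Gamma$ as $o=a_0,a_1,\ldots$ in order of nondecreasing length,
so that $\|a_i\|\le i$. Let $x^*$ be the first occupied vertex among
$xa_0,xa_1,\ldots$, and put $T^*(x,y)=T(x^*,y^*)$. Concatenating chains
shows that $T$ and $T^*$ satisfy the triangle inequality. Translation by an
element $g$ of infinite order is mixing. So $Y(m,n)=T^*(g^m,g^n)$ satisfies
all the hypotheses except possibly integrability, which will follow from
the next result.

\begin{thm}
\label{tail}
For all large $n$ and all $y$ with $\|y\|\le\log^4n$,
\[
\bbP^o[T(o,y)>n]\le\exp\{-\log^{5/2}n\}.
\]
\end{thm}

\noindent{\it Proof.} A {\it network\/} of {\it order\/} $J$ and {\it
span\/} $D\ge1$ consists of finitely many layers, a random set
$H\subset\Gamma$ of {\it holes}, and finite random sets $A_x$, $x\notin H$,
such that, with $s=J^{20}$,
\begin{itemize}
\item[(N1)] $Q_s(x,A_x)\ge J^{-3}$ for all $x\notin H$;
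\item[(N2)] $A_x\cup A_{x'}$ has $\rho$-diameter at most $D$ whenever
$x,x'\notin H$ and $d(x,x')\le1$.
\end{itemize}
Auxiliary randomness is allowed. The {\it weight\/} of a network is the
total weight of its layers.

The proof has four parts. We build one network, show how to improve a
network, iterate, and finally return to the frogs.

\medskip\noindent{\it First step: an initial network.}

\begin{lem}
\label{initial}
For every large integer $m$ there is a network of order $m$, span
$D_0=m^{29}\ell(m^{28})$ and weight $p/2$, whose set of holes is a local
set of size at most $v_0=\exp\{m^{30}\ell(m^{28})\}$ and density at most
$e^{-m}$.
\end{lem}

\noindent{\it Proof.} Put
\[
s=m^{20},\quad Q=Q_s,\quad w=\frac p{16m},\quad\theta=\frac w5,\quad
K=\lceil4/\theta\rceil,\quad L=m^6 .
\]
By Lemma~\ref{green}, $Q(x,y)\le Cm^{-10}$. An {\it attempt\/} consists of
two layers, each of weight $w$ and cost $Ks$. The links of the first are
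the sets of points of $K$-step paths of the chain with kernel $Q$. The
second is a layer of pairs with kernel $Q^2$. Call $z$ {\it large\/} if at
least $L$ vertices lie within $L$ links of $z$ in the first layer. Let
${\cal L}$ be the set of large vertices.

\smallskip
{\it (i) The cascade.} We claim that
\begin{equation}
\label{large}
\bbP[Q(o,{\cal L})\ge m^{-2}]\to1\qquad\mbox{as }m\to\infty .
\end{equation}
Fix a set of $L_0=\lceil m^{3/2}\rceil$ vertices, called seeds, and declare
them discovered. Run the following exploration for $L$ steps, starting with
an empty queue. Remove a vertex $z$ from the queue or, if the queue is
empty, take an unused seed $z$. Look in the first layer for a path in which
$z$ appears once, while the other $K$ entries are distinct and
undiscovered. If there is one, call the step a success, declare the other
entries of one such path discovered, and add them to the queue.

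At most $(K+1)L$ vertices are ever discovered, and $K^2Lm^{-10}\to0$. So
the paths sought at each step have intensity at least $w/4$. The sets of
paths sought at different steps are disjoint. Hence the successes dominate
i.i.d.\ Bernoulli$(\theta)$ variables. By Chernoff's bound, with
probability tending to $1$, the number $N_j$ of successes in the first $j$
steps is at least $\theta j/2$ for all $j\ge L_0$.

On this event the exploration cannot run out of vertices, since that would
require $j=L_0+KN_j$ for some $j$. At the end the queue holds at least
$KN_L-L\ge L$ vertices, all within $L$ links of the last seed used. So
some seed is large.

Now choose the seeds independently with law $Q(o,\cdot)$. With probability
tending to $1$ they are distinct, and hence one of them is large. Given
that $Q(o,{\cal L})<m^{-2}$, the probability that one of them is large is
at most $L_0m^{-2}\to0$. This proves (\ref{large}).

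\smallskip
{\it (ii) Joining large vertices.} We count mergers in a F\o lner set, in
the spirit of Burton and Keane~\cite{BK}. Lengths are controlled by the
girth argument for greedy spanners~\cite{ADDJS}.

Let $F$ attain $\Fol(m^{28})$. Put $h=\lceil2\log_2|F|\rceil+2$ and
$r=h(4L+1)$. Let $\phi(z,z')$ be the probability that $z,z'\in{\cal L}$ and
that no chain of at most $r$ links of the attempt joins them.

Let $F_0$ be the set of vertices of $F$ that lie in a first-layer link not
contained in $F$. By (\ref{layer}) and (\ref{exit}), $\bbE|F_0|\le|F|/L$.
If a large vertex of $F$ is not within $L$ first-layer links of $F_0$, its
$L$-link neighborhood lies in $F$. Choose a maximal family of such vertices
with disjoint neighborhoods. It has at most $|F|/L$ members. Call these
members and the points of $F_0$ {\it centers}. Assign to each vertex of
${\cal L}\cap F$ a center within $2L$ first-layer links.

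Add the pairs of the second layer at independent uniform times. Call a pair
{\it new\/} if its endpoints lie in ${\cal L}\cap F$ and, when it arrives,
they are not yet joined by at most $r$ links. The new pairs define a
multigraph on the centers. It has no cycle of length at most $h$, since
the last pair of such a cycle would not be new. A multigraph with $N$
vertices and more than $2N$ edges has a subgraph of minimum degree at least
three, and hence a cycle of length at most $2\lceil\log_2N\rceil$. So the
number of new pairs is at most twice the number of centers. By the Mecke
formula,
\[
\frac w4\sum_{z,z'\in F}Q^2(z,z')\phi(z,z')\le\frac{4|F|}L .
\]
Left invariance and (\ref{exit}) now give
\begin{equation}
\label{pairs}
\sum_{z,z'}Q(o,z)Q(o,z')\phi(z,z')=\sum_{z'}Q^2(o,z')\phi(o,z')
\le\frac{16}{wL}+\frac{2s}{m^{28}}\le Cm^{-5}.
\end{equation}

\smallskip
{\it (iii) Amplification.} Say that an attempt {\it succeeds at $x$} if,
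for some $z\in B(x,s)$, the set $A$ of vertices within $r$ links of $z$
satisfies $Q(x,A)\ge m^{-3}$. By (\ref{large}), (\ref{pairs}) and Markov's
inequality, with probability at least $1/2$ we have
$Q(o,{\cal L})\ge m^{-2}$, while the unjoined pairs of large vertices have
$Q(o,\cdot)^{\otimes2}$-mass at most $m^{-4}/2$. Then some
$z\in{\cal L}\cap B(o,s)$ is joined to a set of mass at least $m^{-2}/2$.
So an attempt succeeds at any given vertex with probability at least $1/2$.

Take $2m$ independent attempts, of total weight $p/4$. If one of them
succeeds at $x$, let $A_x$ be a corresponding set, chosen by a
left-invariant rule. Add a layer of pairs with kernel $Q_{2s}$, weight
$p/4$ and cost $2s$. For adjacent $x,x'$, the Markov property and
Lemma~\ref{green} give
\[
G_{2s}(z,z')\ge\frac{G_s(z,x)\,G_s(x',z')}{\Delta\,G_s(o,o)} .
\]
Hence the pairs joining $A_x$ to $A_{x'}$ have intensity at least
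$cm^{-6}\sqrt s=cm^4$.

Declare $x$ a hole if $A_x$ is undefined, or if for some neighbor $x'$ the
set $A_{x'}$ is defined and no such pair is present. The density of holes
is at most $4^{-m}+\Delta e^{-cm^4}\le e^{-m}$. Since
$rKs\le m^{28}\log|F|$, (N2) holds with span $D_0$. Finally, whether $x$ is
a hole is determined by the walks started in $B(x,D_0)$, and this ball has
at most $v_0$ vertices. \qed

\medskip\noindent{\it Second step: repairing holes.}

\begin{lem}
\label{repair}
Let $J$ be large, and put $J'=\lfloor J^{3/2}\rfloor$ and $s'=(J')^{20}$.
By adding layers of total weight $1/J$, a network of order $J$ and span $D$
with holes $H$ can be turned into a network of order $J'$ and span
$e^{J'-J}D$ with holes
\[
H'=\{x:\Pw_x[{\cal E}]\ge1/4\}.
\]
Here ${\cal E}$ is the event that during $[0,2s']$ the walk visits $Z$, or
visits $H$ at two times at least $J$ apart. The set $Z$ is an i.i.d.\ subset
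of $\Gamma$ of density $e^{-J^9}$, independent of the old network.
\end{lem}

\noindent{\it Proof.} Let $s=J^{20}$. We construct sets
$H=H^0\supset H^1\supset\dots\supset H^J$ in $J$ rounds. After round $j$,
each $x\notin H^j$ will have a set $A_x$ with
\begin{equation}
\label{weak}
G_{3s}(x,A_x)\ge sJ^{-4}/(2\Delta),
\end{equation}
and (N2) will hold outside $H^j$ with span $(15s)^jD$. The sets $A_x$ with
$x\notin H$ are left unchanged during the rounds.

In round $j$, call $x\in H^{j-1}$ a {\it candidate\/} if it has not been a
candidate before and has a neighbor $u=u(x)$ with
\begin{equation}
\label{escape}
\Pw_u\big[X_i\notin H^{j-1}\mbox{ for }0\le i<J,\ \
X_i\notin H\mbox{ for }J\le i<J+s\big]\ge\frac1{2J}.
\end{equation}
For a candidate $x$, let $A_x$ be the union of the sets $A_z$, over all
$z\notin H$ that can be reached from $u(x)$ in at most $2s$ steps avoiding
$H^{j-1}$. Its diameter is at most $4s(15s)^{j-1}D$. Applying (N1) at $X_J$
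in (\ref{escape}) gives (\ref{weak}).

Add a layer of pairs of weight $J^{-2}$ and cost $7s$. Its walks have
length $l+l'$, where the marks $l$ and $l'$ are independent and uniform on
the integers of $[0,6s)$ and $[0,s)$. Let $x$ be a candidate, and let $x'$
be a neighbor that is a candidate or lies outside $H^{j-1}$. A marked walk
{\it serves\/} $(x',x)$ if, for some $a<3s$ and $i\in[J,J+s)$, we have
$l=a+2+i$ and
\begin{gather*}
X_0\in A_{x'},\qquad (X_a,X_{a+1},X_{a+2})=(x',x,u(x)),\\
X_{a+2},\ldots,X_l\notin H^{j-1},\qquad X_l\notin H,\qquad
X_{l+l'}\in A_{X_l}.
\end{gather*}
Its link then joins $A_{x'}$ to $A_x$.

The time $a+1$ is the last visit to $H^{j-1}$ up to time $l$. So a marked
walk serves at most one pair, and in only one way. Summing over $a$ and
$i$, and using (\ref{weak}), (\ref{escape}) and (N1), the walks serving
$(x',x)$ have intensity at least
\[
\frac{J^{-2}}4\cdot\frac{sJ^{-4}}{2\Delta}\cdot\frac1{\Delta^2}\cdot
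\frac s{6s}\cdot\frac1{2J}\cdot J^{-3}=\frac{J^{10}}{96\Delta^3}.
\]
A candidate $x$ {\it fails\/} if one of its pairs $(x',x)$ is not served.
Given the past, failures are independent, and each has probability at most
$e^{-J^9}$. Using extra coins, declare further failures so that this
probability is exactly $e^{-J^9}$.

Put the failed candidates in $Z$. Remove the other candidates from
$H^{j-1}$ to obtain $H^j$. Then (N2) holds outside $H^j$, because
$8s(15s)^{j-1}D+7s\le(15s)^jD$. After the last round, put each vertex that
was never a candidate in $Z$ independently with probability $e^{-J^9}$.
Every vertex is decided once, by a conditionally independent coin of this
bias. So $Z$ has the stated law and is independent of the old network.

Next consider the holes that remain. If $x\in H^j\setminus Z$ with $j\ge1$,
then (\ref{escape}) fails for all neighbors of $x$. Thus, with probability
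at least $1-1/(2J)$, the walk from $x$ either visits $H^{j-1}$ at a time in
$[1,J]$, or visits $H$ at a time in $(J,J+s]$. Apply this successively for
$j=J,J-1,\ldots,1$. We find that, with probability at least $1/2$, a walk
from a point of $H^J$ visits $Z$, or visits $H$ at two times at least $J$
apart, by time $J^2+J+s\le s'$. By the strong Markov property,
\begin{equation}
\label{avoid}
\Pw_x[\tau_{H^J}>s']\ge1/2\qquad\mbox{for all }x\notin H'.
\end{equation}

For $x\notin H'$, let $A'_x$ be the union of the sets $A_z$ over all $z$
that can be reached from $x$ in at most $s'$ steps avoiding $H^J$. Then
(N2) holds with span $(2s'+1)(15s)^JD\le e^{J'-J}D$. By (\ref{weak}) and
(\ref{avoid}),
\[
3s\,G_{s'}(x,A'_x)\ge\sum_{i<s'/2}\ \sum_{i'<3s}P^{i+i'}(x,A'_x)
\ge\frac{s'}4\cdot\frac{sJ^{-4}}{2\Delta}.
\]
So $Q_{s'}(x,A'_x)\ge J^{-4}/(24\Delta)\ge(J')^{-3}$, which is (N1). \qed

\medskip\noindent{\it General reasoning: iteration.}

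\noindent If $\ell(k)=O(k)$, Lemma~\ref{initial} is already enough and one
can go to the denouement. So assume that $\ell(k)/k$ is unbounded. Then
(\ref{super}) holds. Moreover, there are arbitrarily large integers $m$
with
\begin{equation}
\label{jump}
\ell(e^{\sqrt m})\ge2m^{30}\ell(m^{28}).
\end{equation}
Indeed, otherwise, for each large $k$ the choice $m=\lceil\log^2k\rceil$
would give $m^{28}<k$ and $\ell(k)/k\le\ell(m^{28})/m^{28}$. By induction,
$\ell(k)/k$ would be bounded.

Fix a large $m$ satisfying (\ref{jump}). Start from the network of
Lemma~\ref{initial} and apply Lemma~\ref{repair} repeatedly. We obtain
networks with holes $H_j$, of orders $J_0=m$ and
$J_{j+1}=\lfloor J_j^{3/2}\rfloor$, span at most $D_0e^{J_j}$, and weight at
most $3p/4$. By (\ref{jump}) and (\ref{super}),
\begin{equation}
\label{room}
\Fol(J^{1/3})\ge\max\{v_0^2,J^{1400}\}\ge v_0J^{700}
\qquad\mbox{for all }J\ge e^{3\sqrt m}.
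\end{equation}

Let $\omega_x$ record the walks started at $x$ in the initial network,
translated to $o$, and the indicators that $x$ belongs to the successive
sets $Z$. This is an i.i.d.\ field, and each $H_j$ is a function of it.
However, $H_{j+1}$ depends on $H_j$ in a whole ball, which may be very
large. We get around this by sampling.

Say that $H$ is {\it $(v,g)$-covered\/} if one can choose at random,
independently of $\omega$, a local set of size at most $v$ and density at
most $g$, in such a way that, given $\omega$, each $x\in H$ lies in the
chosen set with probability at least $1/2$. This implies
$\bbP[x\in H]\le2g$. We prove by induction that $H_j$ is
$(v_0J_j^{80},g_j)$-covered, where $g_0=e^{-m}$ and
\begin{equation}
\label{gj}
g_{j+1}=\left\{
\begin{array}{ll}
J_{j+1}^{80}e^{-m}&\mbox{if }J_j<e^{3\sqrt m},\\[2pt]
J_{j+1}^{-150}&\mbox{if }e^{3\sqrt m}\le J_j<v_0,\\[2pt]
\exp\{-J_{j+1}^4\}&\mbox{if }J_j\ge v_0 .
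\end{array}\right.
\end{equation}
In the first case $J_{j+1}\le e^{5\sqrt m}$. Hence $g_j\le J_j^{-150}$ for
every $j$.

Write $J=J_j$, $v=v_0J^{80}$ and $g=g_j$, and use the notation of
Lemma~\ref{repair}. Note that $2s'+1\le3J^{30}$. Let $\hat H$ be the union
of $J$ independent choices of the local set covering $H=H_j$. It has size
at most $Jv$ and density at most $Jg$. It misses a given point of $H$ with
probability at most $2^{-J}$.

Choose $k=8J^7$ independent walks $X^1,\ldots,X^k$ from $o$, of length
$2s'$. Let $\hat H'$ be the set of all $x$ such that
\begin{itemize}
\item one of the translated walks $xX^a$ visits $Z$, or
\item at least $k/8$ of them visit $\hat H$ at two times at least $J$
apart.
\end{itemize}
For fixed choices this is a local set, of size at most
$48J^{38}v\le v_0(J')^{80}$.

Let $x\in H'$. With probability tending to $1$ as $J\to\infty$, at least
$k/8$ of the translated walks satisfy ${\cal E}$, and all the points of $H$
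on them lie in $\hat H$. So $x\in\hat H'$ with probability at least $3/4$.
It therefore suffices to show that $\hat H'$ has density at most $g_{j+1}$
for a set of choices of probability at least $3/4$. For the other choices
we replace $\hat H'$ by the empty set.

The first alternative contributes at most $k(2s'+1)e^{-J^9}\le e^{-J^8}$ to
the density. Let $\pi$ be the probability, averaged over everything, that
$X^1$ visits $\hat H$ at two times at least $J$ apart. By two applications
of Markov's inequality, the density is at most $4(e^{-J^8}+8\pi)$ for
three quarters of the choices.

In the first case of (\ref{gj}) we use $\pi\le3J^{31}g$. Since
$g=J^{80}e^{-m}$ for $j\ge1$, $g_0=e^{-m}$ and $J\ge m$, this gives the
required bound.

In the other two cases, (\ref{room}) shows that Lemmas~\ref{decay}
and~\ref{cov} apply with size $Jv$. Hence
\[
\pi\le9J^{60}(J^{-298}+J^{-300}),
\]
and $4(e^{-J^8}+8\pi)\le J^{-225}\le(J')^{-150}$. This settles the second
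case.

In the third case, the set $S$ that defines $\hat H$ has at most $J^{82}$
points. By Lemma~\ref{decay}, the $k$ sets $\bigcup_{J\le i\le2s'}X^a_iS$
are pairwise disjoint, except for choices of probability at most
\[
k^2(2s'+1)^2|S|^2J^{-300}\le1/4 .
\]
When they are disjoint, the $k$ events that $X^a$ visits $\hat H$ during
$[J,2s']$ are independent. Each has probability at most
$3J^{31}g\le J^{-100}$. The second alternative requires $J^7$ of them to
occur. So the density is at most
\[
e^{-J^8}+2^{8J^7}J^{-100J^7}\le e^{-J^6}\le\exp\{-(J')^4\}.
\]
This completes the induction.

\medskip\noindent{\it Denouement.}

\noindent Take a network of large order $J$, span $D$ and weight at most
$3p/4$, with $\bbP[x\in H]\le g$ for all $x$. Let $s=J^{20}$ and
$\|y\|\le s$. Add a layer of cost $s$ in which the link $\{z,y\}$ has
intensity $\frac p4\Pw_z[\tau_y\le s]$. It satisfies (\ref{layer}) for
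$z\ne y$, with weight $p/4$. Let $R$ be the range of the first $J^{27}$
steps of the first frog at $o$. It is independent of the network.

Except with probability $3J^{27}g$, the set $R$ and a fixed geodesic from
$o$ to $y$ avoid $H$. Split the walk into $J^7$ blocks of $s$ steps. By
(N1), a block that starts at $x\notin H$ visits $A_x$ with conditional
probability at least $J^{-3}$. So the probability that $R$ avoids $H$ and
no block does this is at most $e^{-J^4}$.

If $y\notin H$, then either $y\in A_y$, or the new links from $A_y$ to $y$
have intensity at least
\[
\frac p4\cdot\frac{G_s(y,A_y)}{G_s(o,o)}\ge cJ^7
\]
by Lemma~\ref{green}. When none of these things goes wrong, (N2) gives
$\min_{z\in R}\rho(z,y)\le(J^{27}+s)D+s$. Apply Lemma~\ref{compare}
conditionally on $R$, and add the time $J^{27}$ taken by the first frog. We
get
\begin{equation}
\label{end}
\bbP^o[T(o,y)>J^{28}D]\le6J^{27}g+4e^{-J^4}.
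\end{equation}

If $\ell(k)=O(k)$, use Lemma~\ref{initial} with
$J=m=\lfloor n^{1/90}\rfloor$. Then $D\le m^{58}$ and $g=e^{-m}$, so the
theorem follows from (\ref{end}).

Otherwise, choose $j$ with $e^{2J_j}\le n<e^{2J_{j+1}}$, and use the $j$th
network. For large $n$ we have $J_j^{28}D_0e^{J_j}\le n$,
$g=2\exp\{-J_j^4\}$ and $J_j\ge(\frac12\log n)^{2/3}$. So (\ref{end}) covers
all $\|y\|\le\log^4n$ and is at most $\exp\{-c\log^{8/3}n\}$. This proves
Theorem~\ref{tail}. \qed

\section{Asymptotic shape}
\label{AS}

In this section $\Gamma$ is amenable unless stated otherwise. Except with
probability $(1-p)^{\log^3n}$, the vertex $x^*$ is one of the $xa_i$ with
$i\le\log^3n$. A union bound over these choices and Theorem~\ref{tail}
give, for $d(x,y)\le1$ and large $n$,
\begin{equation}
\label{star}
\bbP[T^*(x,y)>n]+\bbP[T(x^*,x)>n]\le\exp\{-\log^{7/3}n\}.
\end{equation}
In particular $\bar\mu(x):=\bbE T^*(o,x)$ is finite. It satisfies
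\begin{equation}
\label{mubar}
\bar\mu(xy)\le\bar\mu(x)+\bar\mu(y),\qquad
p^2\|x\|\le\bar\mu(x)\le C\|x\| .
\end{equation}

The next lemma follows the blocking argument of \cite[Section~4]{AMP}.

\begin{lem}
\label{ld}
There is $C_1\ge1$ such that, for $n\ge C_1\max\{d(x,y),1\}$,
\[
\bbP[T^*(x,y)>n]+\bbP[T(x^*,y)>n]\le C\exp\{-\log^2n\}.
\]
\end{lem}

\noindent{\it Proof.} We may assume that $n$ is large. Let
$x=x_0,\ldots,x_k=y$ be a geodesic, $Y_i=T^*(x_{i-1},x_i)$ and
$M=\lfloor n^{1/4}\rfloor$. Put $\tilde Y_i=Y_i$ if $Y_i$,
$d(x_{i-1},x_{i-1}^*)$ and $d(x_i,x_i^*)$ are all at most $M$, and put
$\tilde Y_i=0$ otherwise.

The variable $\tilde Y_i$ depends only on the frogs in $B(x_i,2M+1)$. So
the $\tilde Y_i$ with $i$ in a given residue class modulo $4M+3$ are
independent. For $C_1$ large, $\sum\bbE\tilde Y_i\le n/4$. Hoeffding's
inequality, applied in each class, gives
\[
\bbP\Big[\sum\tilde Y_i>n/2\Big]\le CM\exp\{-cn/M^3\}.
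\]
By (\ref{star}), the probability that $\tilde Y_i\ne Y_i$ for some $i$, or
that $T(y^*,y)>n/2$, is at most $Cn\exp\{-c\log^{7/3}n\}$. The triangle
inequality finishes the proof. \qed

\medskip\noindent{\it Proof of Theorem~\ref{linear}.} Since $o^*=o$ under
$\bbP^o$, the first assertion follows from Lemma~\ref{ld}. If $\Gamma$ is
not amenable, then $G=\sum_{i\ge0}P^i$ is bounded on $\ell^2(\Gamma)$ by
Kesten's theorem \cite[Chapter~6]{LP}. Summing over chains of distinct
vertices gives, for $x\ne o$,
\[
\bbP[T(o,x)<\infty]\le\sum_{k\ge1}(\bbE\eta)^kG^k(o,x).
\]
If $\|G\|\,\bbE\eta<1$, the right side is square summable in $x$. \qed

\medskip\noindent{\it Proof of Theorem~\ref{constant}.} By (\ref{mubar}),
Theorem~\ref{kingman} applies. So $T^*(o,g^n)/n$ converges a.s.\ to
$\mu(g)=\lim\bar\mu(g^n)/n\le C\lim\|g^n\|/n$. When $o$ and $g^n$ are
occupied, $T^*(o,g^n)=T(o,g^n)\ge\|g^n\|$. Almost surely, infinitely many
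$g^n$ are occupied, which gives the lower bound. \qed

\medskip
From now on $\Gamma$ has polynomial growth and $\bbE\eta<\infty$. As
Benjamini and Tessera~\cite{BT} did for first passage percolation, we use
concentration to reduce the shape theorem to a statement about $\bar\mu$.
Concentration bounds for the frog model on $\bbZ^d$ are due to
Kubota~\cite{Ku}. A sequence of events is called {\it overwhelming\/} if
the complements have probability $O(n^{-A})$ for every $A$.

\begin{lem}
\label{conc}
With overwhelming probability, the following hold for all $x,y\in B(o,n)$.
\begin{itemize}
\item[(a)] $|T^*(x,y)-\bar\mu(x^{-1}y)|\le n^{2/3}$.
\item[(b)] $|T(x^*,y)-T^*(x,y)|\le C_1n^{1/10}$.
\item[(c)] Each step of an optimal chain from $x^*$ to $y^*$ takes time at
most $C_1n^{1/10}$.
\end{itemize}
\end{lem}

\noindent{\it Proof.} Put $r=n^{1/10}$. Let ${\cal T}$ be the event that,
for all $u,v\in B(o,n^2)$,
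\begin{gather*}
d(u,u^*)\le r,\qquad
\max\{T^*(u,v),T(u^*,v)\}\le C_1\max\{d(u,v),r\},\\
t(u,v)>C_1d(u,v)\quad\mbox{if }d(u,v)\ge r .
\end{gather*}
It depends on finitely many vertices. It is overwhelming by polynomial
growth, Lemma~\ref{ld}, the assumption $\bbE\eta<\infty$, and the
Carne--Varopoulos bound $P^i(u,v)\le2\exp\{-d(u,v)^2/(2i)\}$
\cite[Chapter~13]{LP}.

On ${\cal T}$, an optimal chain from $x^*$ to $y^*$ or to $y$ takes time at
most $2C_1n$. So it stays in $B(o,n^2)$. Each of its steps $u\to v$ has $u$
occupied and $t(u,v)=T(u,v)$. This forces $d(u,v)<r$ and $t(u,v)\le C_1r$,
which proves (c).

For (b), we have $T(x^*,y)\le T^*(x,y)+C_1r$ directly. Conversely, the last
occupied vertex $z$ of an optimal chain from $x^*$ to $y$ is within
distance $r$ of $y$. Hence
$T^*(x,y)\le T(x^*,z)+T^*(z,y)\le T(x^*,y)+C_1r$.

For (a), take two configurations $\omega,\omega'\in{\cal T}$, where now a
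coordinate consists of the frogs at one vertex and their walks. Let
$z_0,\ldots,z_k$ be an optimal chain from $x^*$ to $y^*$ in $\omega$, so
that $k\le2C_1n$. In $\omega'$, apply the triangle inequality for $T^*$
along $x,z_0,\ldots,z_k,y$. Every term is at most $C_1r$. If the two
configurations agree at $z_{i-1}$ and $z_i$, the corresponding term is at
most the time of that step in $\omega$. So if they differ at $N$ of the
$z_i$, then
\[
T^*(x,y)(\omega')\le T^*(x,y)(\omega)+2C_1r(N+1).
\]
By Theorem~\ref{tal}, for every $a$,
\[
\bbP[{\cal T},\,T^*(x,y)\le a]\;
\bbP[{\cal T},\,T^*(x,y)\ge a+n^{2/3}/3]\le\exp\{-cn^{2/15}\}.
\]
Thus $T^*(x,y)$ is within $n^{2/3}/3$ of its median with overwhelming
probability. By Lemma~\ref{ld} its second moment is $O(n^2)$. So its mean
is within $n^{2/3}/3+1$ of the median. A union bound over $x,y$ gives (a).
\qed

\medskip
We need the asymmetric version of Pansu's theorem~\cite{Pa}. It is the case
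of a trivial action in the subadditive theorem of Cantrell and Furman.

\begin{thm}[\cite{CF}, Theorem B]
\label{cf}
Let $\Gamma_0$ be a finitely generated torsion-free nilpotent group. Let
$f:\Gamma_0\to[0,\infty)$ be subadditive and comparable to the word length.
Suppose that for each $\eps>0$ there is a finite set $F$ such that every
$x$ is a product $x_1\cdots x_k$ of elements of $F$ with
$\sum f(x_i)\le(1+\eps)f(x)$. Then there is a Carnot--Carath\'eodory length
$f_\infty$ on $G_\infty$, associated with a possibly asymmetric norm, such
that $f(x_n)/t_n\to f_\infty(g)$ whenever $t_n\to\infty$ and
$\delta_{1/t_n}x_n\to g$.
\end{thm}

Such a length is continuous, satisfies $f_\infty(\delta_tg)=tf_\infty(g)$,
and has a compact unit ball.

\medskip\noindent{\it Proof of Theorem~\ref{shape}.} By Lemma~\ref{conc}
and the Borel--Cantelli lemma, $\bbP^o$-a.s.\ for all large $N$,
\[
|T(o,x)-\bar\mu(x)|\le2N^{2/3}\qquad\mbox{for all }x\in B(o,N).
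\]
Both $\xi_n$ and $\{\bar\mu\le n\}$ lie in $B(o,n/p^2)$. So (\ref{sh1})
follows.

Next we check the last hypothesis of Theorem~\ref{cf} for the restriction
of $\bar\mu$ to $\Gamma_0$. Let $x\in\Gamma_0$, let $a=\bar\mu(x)$ be
large, and put $n=\lceil2a/p^2\rceil$. Fix a configuration in the event
${\cal T}$ for which Lemma~\ref{conc} holds. An optimal chain from $o^*$ to
$x^*$ stays in $B(o,n)$. By (c), it has an occupied vertex $z$ that splits
its time into two halves, up to an error $C_1n^{1/10}$. By (a),
\begin{equation}
\label{mid}
\max\{\bar\mu(z),\bar\mu(z^{-1}x)\}\le\Phi(a):=a/2+Ca^{2/3}.
\end{equation}
Every vertex is within bounded distance of $\Gamma_0$, so we may take
$z\in\Gamma_0$ after increasing $C$. A further increase makes (\ref{mid})
true for small $a$ as well, with $z=o$.

Fix a large $b$. Put $b_0=\bar\mu(x)$ and $b_{i+1}=\Phi(b_i)$, and stop at
the first $j$ with $b_j\le b$. Since $\Phi$ is increasing, iterating
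(\ref{mid}) writes $x$ as a product of $2^j$ elements of the finite set
$\Gamma_0\cap\{\bar\mu\le b\}$, each with $\bar\mu\le b_j$. For $i<j$ we
have $b_{i+1}\le3b_i/4$. Hence
\[
2^jb_j=b_0\prod_{i<j}\big(1+2Cb_i^{-1/3}\big)\le(1+C'b^{-1/3})\,\bar\mu(x),
\]
as required.

Let $\mu_\infty$ be the length given by Theorem~\ref{cf}, and put
${\sf A}=\{\mu_\infty\le1\}$. Fix a realization for which (\ref{sh1})
holds for all large $n$. Suppose that, for infinitely many $n$, some
$x_n\in\Gamma_0\cap\delta_{(1-\eps)n}{\sf A}$ is not in $\xi_n$. Along a
subsequence, $\delta_{1/n}x_n\to g$ with $\mu_\infty(g)\le1-\eps$. Then
$\bar\mu(x_n)/n\to\mu_\infty(g)<1$, contradicting (\ref{sh1}).

Similarly, suppose that for infinitely many $n$ some
$x_n\in\Gamma_0\cap\xi_n$ lies outside $\delta_{(1+\eps)n}{\sf A}$. Since
$x_n\in B(o,n)$, a subsequence of $\delta_{1/n}x_n$ converges to some $g$,
and $\mu_\infty(g)\ge1+\eps$. This again contradicts (\ref{sh1}). So
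(\ref{sh2}) holds. \qed

\section{Remarks about exponential growth}

On every amenable group, Theorem~\ref{linear} shows that $\xi_n$ contains
all but a fraction $C\exp\{-\log^2n\}$ of the ball $B(o,n/C)$, in
expectation. It also shows that the origin is visited at a linear rate.
Indeed, $T(o,z)$ does not depend on the frogs at $z$. So, for large $n$,
the mean number of visits to $o$ by time $(C+1)n$ is at least
\[
p\sum_{z\ne o}\bbP^o[T(o,z)\le Cn]\,G_n(z,o)\ge\frac p2\big(n-G_n(o,o)\big)
\ge\frac{pn}4 .
\]

We have not proved that $\xi_n$ contains an {\it entire\/} ball of linear
radius when the growth is exponential. Our tail bound is too weak for a
union bound over such a ball. The loss occurs in Lemma~\ref{repair}, where
each round multiplies the span by $15s$. Whether an entire ball of linear
radius is visited on every amenable group remains open.

\end{document}
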